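\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
    \newtheorem{thm}{Theorem}[section]
    \newtheorem{claim}[thm]{Claim}
    \newtheorem{corollary}[thm]{Corollary}
    \newtheorem{lemma}[thm]{Lemma}
    \newtheorem{theorem}[thm]{Theorem}
\theoremstyle{definition}
    \newtheorem{remark}[thm]{Remark}
    \newtheorem{setup}[thm]{}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\nd}{\operatorname{nd}}

\begin{document}

\title[Birational actions of higher rank lattices]
{Birational actions of positive entropy of higher rank lattices}
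\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a lattice in a simple Lie group of real rank $r \ge 2$, acting by birational
maps on a projective variety $X$. We prove a superrigidity theorem for the first dynamical
degree: on all of $\Gamma$, its logarithm is a maximum of finitely many linear forms in the
Jordan projection. We deduce that $\dim X \ge r+1$ as soon as one element has positive entropy.
This settles the birational form of Zimmer's conjecture for actions of positive entropy,
including cocompact lattices and positive characteristic. Actions of null entropy are not treated.
\end{abstract}

\subjclass[2020]{14E07, 22E40, 32H50, 37C85}
\keywords{birational map, dynamical degree, lattice, superrigidity, Zimmer program}

\maketitle

\section{Introduction}\label{Intro}

Let $X$ be a normal projective variety over an algebraically closed field, or a compact
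K\"ahler manifold, of dimension $n$. Fix an ample (resp.\ K\"ahler) class $\omega$.
For $g$ in the group $\Bir(X)$ of birational (resp.\ bimeromorphic) self-maps,
the {\it degree} and the {\it first dynamical degree} are
$$\deg(g) := g^*\omega \cdot \omega^{n-1}, \qquad
d_1(g) := \lim_{m \to \infty} \deg(g^m)^{1/m}$$
(cf.\ \cite{Da}, \cite{Hu}). We say that $g$ has {\it positive entropy} if $d_1(g) > 1$,
and {\it null entropy} otherwise.

Let $G$ be a connected simple Lie group with finite centre and real rank $r \ge 2$, and
$\Gamma < G$ a lattice. Zimmer's conjecture says that $\Gamma$ has no interesting action
in small dimension; see \cite{BFH} for diffeomorphisms. Its birational form predicts that
$n \ge r$ whenever a homomorphism $\Gamma \to \Bir(X)$ has infinite image.

For automorphisms of compact K\"ahler manifolds this is a theorem of Cantat \cite{Ca04},
refined by Cantat and Zeghib \cite{CZ}. There, Margulis' superrigidity theorem applies to the
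action on cohomology, and the Hodge index theorem bounds the rank.
Campana, Wang and Zhang \cite[Theorem 1.1]{CWZ} treated arbitrary automorphism groups of
minimal threefolds by first removing the radical of the Zariski closure of the action on $\NS(X)$.

Birational maps do not act functorially on a finite-dimensional cohomology group, and $d_1(g)$
can be transcendental \cite{BDJK}. The case of surfaces is due to D\'eserti \cite{De} and
Cantat \cite{Ca11}. In higher dimension, Cantat and Xie \cite{CX} proved $n \ge r$ for
non-cocompact arithmetic lattices in characteristic zero. Their method is $p$-adic and uses
the congruence subgroup property, which is unknown for many cocompact lattices.

Write $G = K \exp(\fa^+) K$ for a Cartan decomposition, where $\fa^+$ is a closed Weyl chamber in
$\fa \cong \R^r$, and let $W$ be the Weyl group. Denote by $\kappa : G \to \fa^+$ the
{\it Cartan projection} and by
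$$J(g) := \lim_{m \to \infty} \kappa(g^m)/m$$
the {\it Jordan projection}.

\begin{theorem}\label{ThA}
For every homomorphism $\Gamma \to \Bir(X)$ there are nonzero dominant linear forms
$\chi_1, \dots, \chi_s$ on $\fa$ $(s \ge 0)$ and a constant $c$ with the following properties.
\begin{itemize}
\item[(1)] $|W\chi_1| + \cdots + |W\chi_s| \le n$.
\item[(2)] $\log d_1(\gamma) = \max\{0, \chi_1(J(\gamma)), \dots, \chi_s(J(\gamma))\}$
for every $\gamma \in \Gamma$.
\item[(3)] $\log \deg(\gamma) \ge \chi_i(\kappa(\gamma)) - c$ for every $\gamma \in \Gamma$
and every $i$.
\end{itemize}
\end{theorem}

In outline, the proof resembles that of \cite{CWZ}: pass to the semi-simple part of the action on nef
classes, then bound it by the Hodge index theorem. No Zariski closure is available here.
Theorem \ref{ThDec} replaces the passage to the semi-simple part, and the key step, Theorem
\ref{ThKey}, replaces Margulis' theorem.

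\par \vskip 0.5pc
Let $w(G)$ be the least cardinality of a nonzero $W$-orbit in $\fa^*$. It depends only on the
restricted root system:
$$\begin{array}{c|ccccccc}
\text{type} & A_r & B_r, C_r, BC_r, D_r & E_6 & E_7 & E_8 & F_4 & G_2 \\ \hline
w(G) & r+1 & 2r & 27 & 56 & 240 & 24 & 6
\end{array}$$
Here is the application to Zimmer's conjecture.

\begin{theorem}\label{ThB}
Suppose that $\Gamma \to \Bir(X)$ has an element of positive entropy in its image. Then
$$n \, \ge \, w(G) \, \ge \, r+1 .$$
If $n = r+1$, then $G$ is of type $A_r$ and $\log d_1 = t \, \varpi \circ J$ on $\Gamma$,
where $t > 0$ and $\varpi$ is the first or the last fundamental weight.
\end{theorem}

\begin{corollary}\label{CorA}
In the situation of Theorem $\ref{ThB}$, let $|\gamma|$ be a word length on $\Gamma$. Then there
is a $c > 1$ such that
$$|\gamma|/c - c \, \le \, \log \deg(\gamma) \, \le \, c|\gamma| + c \qquad (\gamma \in \Gamma).$$
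If $\Gamma$ is cocompact, every element of infinite order has positive entropy.
\end{corollary}

The bound $n \ge w(G)$ is optimal for the split groups of types $A_r$, $C_r$, $D_r$, $E_6$ and $E_7$.
Indeed, their groups of integral points act on $\Z^{w(G)}$ through a minuscule representation,
hence on $\BPP^{w(G)}$ by monomial maps, and $d_1$ is then the spectral radius.

\begin{remark}\label{Rem1}
(1) We do not prove the full birational conjecture. Theorem \ref{ThB} shows that every element of
a counterexample has null entropy. We obtain no bound on $r$ for such actions.

(2) For $n = 3$, Theorem \ref{ThB} forces the type $A_2$. This is a birational counterpart, for
lattices, of the alternative $\SL_3(\R)$ or $\SL_3(\C)$ in \cite[Theorem 1.1]{CWZ}.
Our argument does not exclude the other two real groups of type $A_2$.

(3) Several ideas are borrowed. The action on classes over all birational models comes from
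\cite{Ca11} and \cite{DF}. The inequalities of Lemma \ref{ineq} are known (cf.\ \cite{HX},
\cite[\S 2]{Hu}), and Hu and Jiang introduced the first of them into the study of degree growth.
Multiplying by an invariant product of nef classes is the device of quasi-nef sequences
\cite{Zh}, \cite{CWZ}. Section \ref{bd} adapts Furstenberg's theory of random matrices
\cite{Fu63} and the avalanche principle (cf.\ \cite{DK}). The use of singular elements and of
commuting root groups in Section \ref{hr} goes back to Margulis \cite{Ma} and to Katok and
Spatzier \cite{KS}. Lemma \ref{count} is a quantitative form of the rank bound of Dinh and
Sibony \cite{DS}.
\end{remark}

\section{Nef classes and group actions}\label{nef}

We isolate the properties of nef classes that will be used, and cut an action into irreducible
pieces.

\begin{setup}\label{term} {\bf Terminology and notation.}
A {\it Hodge cone} of dimension $n \ge 1$ is a convex cone $\CC \ni 0$ spanning a real vector
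space $V$, together with a symmetric $n$-linear form on $V$, written as a product. The elements of
$\CC$ are called {\it nef}, and we require:
\begin{itemize}
\item[(a)] products of $n$ nef classes are non-negative, and some nef class $\omega$ is {\it big},
i.e., $\omega^n > 0$;
\item[(b)] if $\Theta$ is a product of $n-2$ nef classes, the form $(x,y) \mapsto xy\Theta$ is not
positive definite on any plane.
\end{itemize}
We fix a big $\omega$ with $\omega^n = 1$. A {\it $\Gamma$-cone} is a Hodge cone with a linear action
of a group $\Gamma$ preserving $\CC$ and the product. For $g \in \Gamma$ set
$$\deg_p(g) := (g\omega)^p\omega^{n-p}, \qquad d_1(g) := \lim_{m \to \infty} \deg_1(g^m)^{1/m}.$$
We write $\deg_1(g \,|\, \CC)$ and $d_1(g \,|\, \CC)$ when the cone has to be named.

For $X$ as in the introduction, let $V$ be the direct limit, under pullback, of the spaces
$N^1(X')_{\R}$ (resp.\ $H^{1,1}(X',\R)$) over all normal projective (resp.\ smooth K\"ahler)
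modifications $X' \to X$. Let $\CC_X$ be the union of the nef cones. Condition (b) is the
mixed Hodge index theorem (cf.\ \cite[\S 2]{Hu}). So $\CC_X$ is a $\Bir(X)$-cone, with
$g\alpha := (g^{-1})^*\alpha$.

We write $\alpha \preceq \beta$ if $\alpha B \le \beta B$ for every product $B$ of $n-1$ nef classes.
The {\it numerical dimension} $\nd(\alpha)$ of a nef class is the largest $j$ with
$\alpha^j\omega^{n-j} > 0$. The {\it rank} of a convex subcone of $\CC$ is the maximum of $\nd$ on it.
A {\it flat} is a convex subcone $F \ni 0$ which contains every nef $\alpha$ with
$\alpha \preceq \beta$ for some $\beta \in F$. A convex subcone generates a flat of the same rank.

Fix a non-principal ultrafilter $\UU$ on $\N$. The {\it ultrapower} $\CC^*$ is the cone of sequences
$(\alpha_k)$ in $\CC$ with $\alpha_k\omega^{n-1}$ bounded, products being defined as limits along
$\UU$. These limits are finite by (\ref{siu}) below, and (a), (b) pass to the limit. So $\CC^*$ is a
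$\Gamma$-cone, which contains $\CC$ as the constant sequences. We call $\CC$ {\it irreducible} if no
flat of $\CC^*$ of rank between $1$ and $n-1$ has a finite $\Gamma$-orbit. This property is inherited
by subgroups of finite index.
\end{setup}

\begin{theorem}\label{ThDec}
Let $\Gamma$ be a group none of whose finite-index subgroups has a nonzero homomorphism to $\R$,
and $\CC$ a $\Gamma$-cone of dimension $n$. After passing to a finite-index subgroup, there are
irreducible $\Gamma$-cones $\CC_1, \dots, \CC_t$, whose dimensions add up to $n$, and a constant $c$
such that for all $g \in \Gamma$
$$\deg_1(g \,|\, \CC_i) \le c \deg_1(g \,|\, \CC), \qquad
d_1(g \,|\, \CC) = \max_i \, d_1(g \,|\, \CC_i).$$
\end{theorem}

Three lemmas prepare the proof. Below, $C$ denotes constants depending only on the dimension.

\begin{lemma}\label{ineq}
Let $\CC$ be a Hodge cone of dimension $n$.
\begin{itemize}
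\item[(1)] Let $Q(x,y) = xy\Theta$ be as in {\rm (b)}. For nef $x, y, z, w$,
$$\big| \sqrt{Q(x,w)Q(y,z)} - \sqrt{Q(x,z)Q(y,w)} \big| \le \sqrt{Q(x,y)Q(z,w)} .$$
\item[(2)] Let $A$, $B$, $\Theta$ be products of $k$, $l$, $n-k-l$ nef classes, and let $y$ be nef. Then
$$(AB\Theta)(y^{k+l}\Theta) \le C \, (Ay^l\Theta)(y^kB\Theta).$$
\end{itemize}
\end{lemma}

\begin{proof}
(1) The Gram matrix of the four classes has at most one positive eigenvalue. This remains true when
its non-negative diagonal is replaced by zero. The new matrix has trace zero, hence determinant $\le 0$.
If $a, b, c$ are the three square roots in (1), this determinant is
$-(a+b+c)(-a+b+c)(a-b+c)(a+b-c)$. So $a, b, c$ satisfy the triangle inequalities.

(2) Adding $\varepsilon\omega$ to every class, we may assume that all products are positive. Let $P_{ij}$
be obtained from $AB\Theta$ by keeping the first $i$ factors of $A$ and the first $j$ factors of $B$, and
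replacing their other factors by $y$. Taking two of the four classes in (1) equal to $y$, we get
$P_{ij}P_{i-1,j-1} \le 4P_{i,j-1}P_{i-1,j}$. Multiply over $1 \le i \le k$ and $1 \le j \le l$.
\end{proof}

The case $k = 1$, $l = n-1$ of (2) is Siu's inequality: for $\alpha$ nef and $\eta$ big,
\begin{equation}\label{siu}
\alpha \, \preceq \, C \, \frac{\alpha\eta^{n-1}}{\eta^n} \, \eta .
\end{equation}
Hence $\nd$ does not depend on $\omega$, and $\deg_p$ depends on it only up to a bounded factor.
Also, a product of nef classes vanishes if $j+1$ of its factors lie in a subcone of rank $j$.
From (2) and (b) we get
\begin{equation}\label{sub}
\deg_p(gh) \le C\deg_p(g)\deg_p(h), \qquad \deg_{p-1}\deg_{p+1} \le \deg_p^2 .
\end{equation}
In particular the limit $d_1(g)$ exists, and $1 \le \deg_p \le \deg_1^p$.
Note also that $\deg_{n-p}(g) = \deg_p(g^{-1})$.

\begin{lemma}\label{flat}
\begin{itemize}
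\item[(1)] Let $L$ be nef with $0 < j := \nd(L) < n$. There is a constant $c$ such that for every nef $\alpha$
$$\alpha \, \preceq \, c \, (\alpha\omega^{n-1}) \, L + c \, (\alpha L^j\omega^{n-j-1}) \, \omega .$$
\item[(2)] Two flats $F \subseteq F'$ of the same rank are equal.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Set $a = \alpha\omega^{n-1}$ and $a' = \alpha L^j\omega^{n-j-1}$, so that $a' = O(a)$.
For $\eta = L + \varepsilon\omega$ with $0 < \varepsilon \le 1$, we have
$\eta^n \ge \varepsilon^{n-j}L^j\omega^{n-j}$ and
$\alpha\eta^{n-1} = O(\varepsilon^{n-j}a + \varepsilon^{n-j-1}a')$. So (\ref{siu}) gives
$\alpha \preceq c\,(a + a'/\varepsilon)(L + \varepsilon\omega)$. Take $\varepsilon = a'/(a+a')$
if $a' > 0$, and let $\varepsilon \to 0$ otherwise.

(2) If the rank $j$ is $0$ or $n$, use (\ref{siu}). Otherwise pick $L \in F$ with $\nd(L) = j$.
For $\alpha \in F'$ we have $\alpha L^j\omega^{n-j-1} = 0$, so $\alpha \in F$ by (1).
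\end{proof}

\begin{lemma}\label{fact}
Let $F$ be a convex subcone of rank $e$, and $L \in F$ with $L^e\omega^{n-e} = 1$. For $\beta_i \in F$
and nef $\alpha_j$,
$$\beta_1 \cdots \beta_e \, \alpha_1 \cdots \alpha_{n-e} =
(\beta_1 \cdots \beta_e \, \omega^{n-e})(L^e \alpha_1 \cdots \alpha_{n-e}).$$
\end{lemma}

\begin{proof}
Adding $\varepsilon L$ to the $\beta_i$ and $\varepsilon\omega$ to the $\alpha_j$, we may assume that the numbers
$P_{ij} := \beta_1 \cdots \beta_i L^{e-i}\alpha_1 \cdots \alpha_j\omega^{n-e-j}$ are positive.
Apply Lemma \ref{ineq}(1) to $(x,y,z,w) = (\beta_i, L, \omega, \alpha_j)$, with $\Theta$ made of the other
factors of $P_{ij}$. The term $Q(\beta_i, L)$ has $e+1$ factors in $F$, so it vanishes. Thus
$P_{ij}P_{i-1,j-1} = P_{i,j-1}P_{i-1,j}$. Multiply over all $i$ and $j$.
\end{proof}

\begin{setup}
{\bf Proof of Theorem \ref{ThDec}}
\end{setup}

We use induction on $n$. Consider the triples $(\Gamma', \CC', F)$, where $\Gamma' \le \Gamma$ has finite
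index, $\CC'$ is a $\Gamma'$-cone of dimension $n$ containing $\CC$ (compatibly with the action and the
product), and $F \subseteq \CC'$ is a $\Gamma'$-stable convex subcone of positive rank.
Choose a triple for which this rank $e$ is minimal. If $e = n$, then $\CC$ is irreducible and we are done.
So let $e < n$. We may replace $(\Gamma, \CC)$ by $(\Gamma', \CC')$, as this does not change the degrees.

Take $L \in F$ with $L^e\omega^{n-e} = 1$. The product $\beta_1 \cdots \beta_e\omega^{n-e}$ makes $F$ a Hodge
cone of dimension $e$, with big class $L$. The product $L^e\alpha_1 \cdots \alpha_{n-e}$ makes $\CC$ a Hodge cone
of dimension $n-e$, which we denote by $\CC/F$. By Lemma \ref{fact}, $\Gamma$ multiplies each of these two
products by a positive character. The characters are trivial by assumption, so $F$ and $\CC/F$ are
$\Gamma$-cones. By (\ref{siu}), their degrees $\deg_1$ are $O(\deg_1(g \,|\, \CC))$.

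Lemma \ref{ineq}(2), with $A = \beta$, $B = \omega^{e-1}$, $y = L$ and $\Theta = \omega^{n-e}$, gives
\begin{equation}\label{mass}
\beta\omega^{n-1} \le c \, \beta L^{e-1}\omega^{n-e} \qquad (\beta \in \CC).
\end{equation}
Hence $F^* \subseteq \CC^*$. A flat of $F^*$ of rank between $1$ and $e-1$ is a convex subcone of $\CC^*$,
again of rank between $1$ and $e-1$. By the minimality of $e$ its orbit is infinite. So $F$ is irreducible.

Now apply Lemma \ref{flat}(1) to $\alpha = h\omega$, translate by $g$, multiply by $\omega^{n-1}$ and use (\ref{mass}):
$$\deg_1(gh \,|\, \CC) \le c \deg_1(g \,|\, F)\deg_1(h \,|\, \CC) + c \deg_1(g \,|\, \CC)\deg_1(h \,|\, \CC/F).$$
Take $g = f^l$ and $h = f^{lm}$, and let $m \to \infty$. We obtain
$$d_1(f \,|\, \CC)^l \le \max\{c\deg_1(f^l \,|\, F), \, d_1(f \,|\, \CC/F)^l\}.$$
Letting $l \to \infty$, we see that $d_1(f \,|\, \CC)$ is the maximum of $d_1(f \,|\, F)$ and $d_1(f \,|\, \CC/F)$.
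The induction hypothesis for $\CC/F$ finishes the proof. \qed

\section{Boundary maps for irreducible cones}\label{bd}

Let $\Gamma$ be a countable group, $\mu$ a probability measure on $\Gamma$ with full support, and $(B,\nu)$ its
Poisson boundary. We use the following universal property. Let $t_1, t_2, \dots$ be independent with law $\mu$.
If $Y$ is a standard Borel $\Gamma$-space and a measurable $Y$-valued function satisfies
$\xi(t_1, t_2, \dots) = t_1\xi(t_2, t_3, \dots)$ almost surely, then the law of $\xi$ is the image of $\nu$
under a measurable equivariant map $B \to Y$.

\begin{theorem}\label{ThBd}
Let $\CC$ be an irreducible $\Gamma$-cone on which $\deg_1$ is unbounded. Then there are an integer $p \ge 1$,
a measurable function $k : B \times B \to \R_{>0}$ and measurable cocycles
$c^{\pm} : \Gamma \times B \to \R_{>0}$ such that:
\begin{itemize}
\item[(1)] $k(x,y) = c^+(\gamma,x) \, c^-(\gamma,y) \, k(\gamma x, \gamma y)$ almost everywhere.
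\item[(2)] For every $\varepsilon > 0$ there is an $R$ such that, for every $\gamma \in \Gamma$,
$$\big| \log \big( c^+(\gamma,x)k(\gamma x,y) \big) - p\log\deg_1(\gamma) \big| \le R$$
outside a set of $\nu \otimes \nu$-measure at most $\varepsilon$.
\end{itemize}
\end{theorem}

{\it The rest of this section proves Theorem} \ref{ThBd}.
Let $e$ be the dimension of $\CC$. Let $p$ be the largest integer such that $\deg_p/\deg_1^p$ is bounded below
by a positive constant on $\Gamma$. Then $1 \le p < e$, because $\deg_e = 1$. Set $q := e-p$ and
$$\tau := \deg_{p-1}\deg_{p+1}/\deg_p^2 \, \le 1 .$$
Since $\tau = O(\deg_{p+1}/\deg_1^{p+1})$, the maximality of $p$ gives $\inf \tau = 0$. By (\ref{sub}),
\begin{equation}\label{gap}
\deg_p(gh) \ge \delta\deg_p(g)\deg_p(h) \quad \Longrightarrow \quad
\tau(gh) \le C\delta^{-2}\tau(g)\tau(h).
\end{equation}

\begin{claim}\label{NC}
For every $\varepsilon > 0$ there is a $\delta > 0$ with the following property. If $\lambda$ is a probability measure on
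$\Gamma$ with $\|\mu * \lambda - \lambda\| \le \delta$ in total variation, then for every $g \in \Gamma$
$$\lambda\{h \, ; \, D(gh) < \delta D(g)D(h)\} < \varepsilon ,$$
both for $D = \deg_p$ and for $D = \deg_q$.
\end{claim}

\begin{proof}
By the choice of $p$, it is enough to treat $D(g) = \deg_1(g)$ (first case) and $D(g) = \deg_1(g^{-1})$
(second case). Suppose that for each $k$ the assertion fails with $\delta = 1/k$, for some $\lambda_k$ and $g_k$.

Let $\Gamma$ act diagonally on $S := \Gamma^{\N}$. For subsets $A_k \subseteq \Gamma$, give the set
$\{s \, ; \, s_k \in A_k \text{ for $\UU$-almost all } k\}$ the mass $\lim_{\UU}\lambda_k(A_k)$. This is a finitely
additive probability on an algebra of subsets of $S$. Its finitely additive extensions to all subsets form a non-empty
compact convex set. This set is stable under the continuous affine map $\fm \mapsto \sum_t \mu(t) \, t\fm$, since
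$\|\mu * \lambda_k - \lambda_k\| \to 0$. Let $\fm$ be a fixed point.

For $s \in S$, put $\beta_s := (s_k\omega/\deg_1(s_k)) \in \CC^*$, a class with $\nd(\beta_s) \ge 1$. Let $Z_s$ be the flat generated by
$$\Big\{\alpha \in \CC^* \, ; \, \lim_{\UU} \, \alpha_k(s_k\omega)^{e-1}/\deg_1(s_k^{-1}) = 0\Big\}.$$
This subcone contains no big class: if $\alpha$ is big, then (\ref{siu}) gives $\omega \preceq c\alpha_k$ for $\UU$-almost
all $k$, and the limit is at least $1/c$. So $Z_s$ has rank $< e$. Both $Z_s$ and the flat generated by $\beta_s$ depend
equivariantly on $s$.

For a flat $F$ of $\CC^*$, let $E(F)$ be $\{s \, ; \, \beta_s \in F\}$ in the first case and $\{s \, ; \, F \subseteq Z_s\}$ in
the second. Put $u := (g_k^{-1}) \in S$. Our assumption implies $\fm(E(F)) \ge \varepsilon$, where $F = Z_u$ in the first
case and $F$ is generated by $\beta_u$ in the second. Among the flats with $\fm(E(F)) > 0$, let $j$ be the minimal rank
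in the first case and the maximal rank in the second. Then $1 \le j \le e-1$.

Let $F \ne F'$ be flats of rank $j$. By Lemma \ref{flat}(2), $F \cap F'$ has rank $< j$, and the flat generated by $F + F'$
has rank $> j$. So $\fm(E(F) \cap E(F')) = 0$ in both cases. Therefore $\fm(E(F))$ attains its maximum over flats of
rank $j$ on a non-empty finite set. Since
$$\fm(E(F)) = \sum_t \mu(t) \, \fm(E(t^{-1}F)),$$
this finite set is $\Gamma$-stable. This contradicts irreducibility.
\end{proof}

For large $N$, Claim \ref{NC} applies to $\mu_N := \frac1N\sum_{m=1}^N \mu^{*m}$ and to all its right translates.

\begin{claim}\label{tau}
For every $\eta > 0$, we have $\mu_N\{\tau < \eta\} \to 1$ as $N \to \infty$.
\end{claim}

\begin{proof}
The function $\theta(g) := \liminf_N \mu_N\{h \, ; \, \tau(gh) < \eta\}$ satisfies
$\theta(g) \ge \sum_t \mu(t)\theta(gt)$. Fix $\varepsilon > 0$. By Claim \ref{NC} and (\ref{gap}), there is an $\eta_0 > 0$
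such that $\theta(g) \ge 1 - \varepsilon$ whenever $\tau(g) < \eta_0$.

Take $\delta$ from Claim \ref{NC} for the value $1/4$, an $N \ge 2/\delta$, and a finite set $T$ with $\mu_N(T) > 1/2$.
For any $g, s \in \Gamma$, Claim \ref{NC} for the right translate of $\mu_N$ by $s$ provides $h \in T$ with
$\deg_p(ghs) \ge \delta\deg_p(g)\deg_p(hs)$. Then $\tau(ghs) \le c\,\tau(s)$, with $c$ independent of $g$ and $s$.
Fix $s$ with $c\,\tau(s) < \eta_0$, and let $b > 0$ be the minimum of $\mu$ on $Ts$. If $\theta_0 := \inf\theta$ were less than
$1 - \varepsilon$, we would get $\theta(g) \ge \theta_0 + b(1 - \varepsilon - \theta_0)$ for every $g$, which is absurd.
So $\theta(1) \ge 1 - \varepsilon$.
\end{proof}

For $g, h \in \Gamma$ define
$$\langle g,h \rangle := \frac{(g\omega)^p(h\omega)^q}{\deg_p(g)\deg_q(h)} \, \le C, \qquad
\rho(g,g') := \sup_h |\langle g,h \rangle - \langle g',h \rangle| .$$

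\begin{claim}\label{aval}
For all $\varepsilon, \delta > 0$ there is an $\eta > 0$ such that the inequalities $\tau(g) < \eta$ and
$\deg_p(gh) \ge \delta\deg_p(g)\deg_p(h)$ imply $\rho(gh,g) \le \varepsilon$.
\end{claim}

\begin{proof}
Let $h' \in \Gamma$ and $(x,y,z,w) := (gh\omega, g\omega, \omega, h'\omega)$. For $0 \le i \le p$ and $0 \le j \le q$ set
$$m_{ij} := \frac{x^iy^{p-i}z^{q-j}w^j}{(x^iy^{e-i})(y^pz^q)(z^{e-j}w^j)} .$$
Then $m_{00} = 1$, $m_{p0} \ge \delta$, $m_{0q} = \langle g,h' \rangle$ and $m_{pq}/m_{p0} = \langle gh,h' \rangle$.
Lemma \ref{ineq}(2), used once to replace factors $x$ by $y$ and once to replace factors $w$ by $z$, gives
\begin{equation}\label{mono}
m_{ij} \le C\,m_{i'j'} \qquad (i' \le i, \,\, j' \le j).
\end{equation}
For $i, j \ge 1$ let $Q$ be the form defined by $\Theta = x^{i-1}y^{p-i}z^{q-j}w^{j-1}$. The same two replacements give
\begin{align*}
Q(x,y) &\le C\,(x^iy^{e-i})\deg_{p+1}(g)\,(z^{e-j+1}w^{j-1}), \\
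Q(z,w) &\le C\,(x^{i-1}y^{e-i+1})\deg_{p-1}(g)\,(z^{e-j}w^j).
\end{align*}
So Lemma \ref{ineq}(1) becomes
$$\big|\sqrt{m_{ij}m_{i-1,j-1}} - \sqrt{m_{i,j-1}m_{i-1,j}}\big| \le C\sqrt{\tau(g)} .$$

If the claim fails, we may pass to the limit along triples $(g,h,h')$ with $\tau(g) \to 0$. We obtain an array satisfying
(\ref{mono}), $m_{00} = 1$, $m_{p0} \ge \delta$ and $m_{ij}m_{i-1,j-1} = m_{i,j-1}m_{i-1,j}$, but with
$m_{pq} \ne m_{p0}m_{0q}$. If $m_{0q} = 0$, then $m_{pq} = 0$ by (\ref{mono}), a contradiction. If $m_{0q} > 0$, then all
$m_{i0}$ and $m_{0j}$ are positive by (\ref{mono}). Induction on $i+j$ then gives $m_{ij} = m_{i0}m_{0j}$, again a contradiction.
\end{proof}

Let $Y^+$ be the separated completion of $(\Gamma,\rho)$. Exchanging the two arguments of $\langle \, , \rangle$, and $p$ with $q$,
we get a second space $Y^-$. The function $\langle \, , \rangle$ extends continuously to $Y^+ \times Y^-$. Set
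$$c^+(\gamma,g) := \frac{\deg_p(\gamma g)}{\deg_p(g)} = \deg_p(\gamma)\langle g,\gamma^{-1} \rangle, \qquad
c^-(\gamma,h) := \frac{\deg_q(\gamma h)}{\deg_q(h)} .$$
For fixed $\gamma$ these are Lipschitz functions on $Y^{\pm}$, bounded away from $0$ and $\infty$, and
\begin{equation}\label{equiv}
\langle g,h \rangle = c^+(\gamma,g) \, c^-(\gamma,h) \, \langle \gamma g, \gamma h \rangle .
\end{equation}
Hence left translation extends to an action of $\Gamma$ on $Y^{\pm}$ by Lipschitz maps, and $c^{\pm}$ are cocycles.

\begin{claim}\label{conv}
There are measurable equivariant maps $\xi^{\pm} : B \to Y^{\pm}$ such that $\mu_N$ converges weakly to $\xi^{\pm}_*\nu$ on $Y^{\pm}$.
\end{claim}

\begin{proof}
We treat $Y^+$. The same proof applies to $Y^-$, with $\deg_q$ and $\tau(g^{-1})$ in place of $\deg_p$ and $\tau(g)$, because
Claims \ref{tau} and \ref{aval} use only Claim \ref{NC} and $\inf\tau = 0$.

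Put $\varepsilon(g) := \limsup_N \int \rho(gh,g) \, d\mu_N(h)$. By Claims \ref{NC} and \ref{aval}, $\varepsilon(g) \to 0$ as
$\tau(g) \to 0$. Let $g_m := t_1 \cdots t_m$ and $\varepsilon_m := \E \, \varepsilon(g_m)$. By Claim \ref{tau}, the Ces\`aro
means of $\varepsilon_m$ tend to $0$. Average the inequality $\rho(g_m,g_{m'}) \le \rho(g_m,g_l) + \rho(g_l,g_{m'})$ over
$1 \le l \le N$, and let $N \to \infty$. This gives
$$\E \, \rho(g_m,g_{m'}) \le \varepsilon_m + \varepsilon_{m'} .$$
So a subsequence of $(g_m)$ converges in $L^1$ to a random point $\xi \in Y^+$, and $\E \, \rho(g_m,\xi) \le \varepsilon_m$ for all $m$.
Hence $\mu_N$ converges weakly to the law of $\xi$. Along a subsequence with $\varepsilon_{m-1} + \varepsilon_m \to 0$, the identity
$g_m = t_1(t_2 \cdots t_m)$ yields $\xi(t_1, t_2, \dots) = t_1\xi(t_2, \dots)$. Now apply the universal property of $B$.
\end{proof}

We can now finish the proof. Pull back $\langle \, , \rangle$ and $c^{\pm}$ by $\xi^{\pm}$ to define $k$ and $c^{\pm}$ on $B$.
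Then (1) is (\ref{equiv}). For $g, h \in \Gamma$ we have
$$c^+(\gamma,g)\langle \gamma g,h \rangle = \frac{\deg_p(h^{-1}\gamma g)}{\deg_p(h^{-1})\deg_p(g)} .$$
By (\ref{sub}) this is at most $C\deg_p(\gamma)$. Apply Claim \ref{NC} to $\deg_p(\gamma g)$, and then to
$\deg_q((\gamma g)^{-1}h) = \deg_p(h^{-1}\gamma g)$. For large $N$, the quotient is thus at least $\delta^2\deg_p(\gamma)$ on a set of
$\mu_N \otimes \mu_N$-measure at least $1 - 2\varepsilon$. These are closed conditions on $Y^+ \times Y^-$, so they pass to the weak limit.
Since $\deg_p$ is comparable to $\deg_1^p$, we get (2). The case $\gamma = 1$ shows that $k > 0$ almost everywhere.
{\it This proves Theorem} \ref{ThBd}.

\section{Lattices of higher rank}\label{hr}

Let $G$ and $\Gamma$ be as in the introduction. Write $A = \exp\fa$, let $M$ be the centralizer of $A$ in $K$, and let $P = MAN$ and
$P^- = MAN^-$ be opposite minimal parabolic subgroups. For $h = vman \in N^-MAN$, set $H(h) := \log a$. We shall use the following theorems.
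\begin{itemize}
\item[(i)] There is a probability measure on $\Gamma$ with full support whose Poisson boundary is $G/P$ with its $K$-invariant
probability $\nu$ (\cite{Fu71}, \cite{LS}, \cite{Ka}).
\item[(ii)] Every element $a \ne 1$ of $A$ acts ergodically on $\Gamma \backslash G$ (Moore, cf.\ \cite[Theorem 2.2.6]{Zi}).
\item[(iii)] The universal cover $\widetilde{G}$ of $G$ has property (T). So lattices in $G$ or $\widetilde{G}$ have no nonzero
homomorphism to $\R$ (cf.\ \cite[\S 1.7, \S 3.5]{BHV}).
\item[(iv)] Some conjugate of $\Gamma$ meets $MA$ in a cocompact subgroup (\cite{PR}).
\end{itemize}

\begin{theorem}\label{ThKey}
Let $\CC$ be an irreducible $\Gamma$-cone of dimension $e$ on which $\deg_1$ is unbounded. Then there is a nonzero dominant
$\chi \in \fa^*$ such that $|W\chi| \le e$ and
$$\log\deg_1(\gamma) = \chi(\kappa(\gamma)) + O(1) \qquad (\gamma \in \Gamma).$$
\end{theorem}

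{\it To prove Theorem} \ref{ThKey}, apply Theorem \ref{ThBd} to the measure in (i), and identify the second copy of $G/P$ with $G/P^-$.
Thus $\phi := \log k$ is a Borel function on $G/P \times G/P^-$. By Theorem \ref{ThBd}(1), the cross-ratio
$$b(x,x';y,y') := \phi(x,y) - \phi(x,y') - \phi(x',y) + \phi(x',y')$$
is $\Gamma$-invariant. We first show that it is $G$-invariant.

\begin{claim}\label{split}
For every $h \in G$ there are measurable functions $\sigma(h,\cdot)$ and $\sigma'(h,\cdot)$ such that almost everywhere
$$\phi(x,y) - \phi(hx,hy) = \sigma(h,x) + \sigma'(h,y).$$
\end{claim}

\begin{proof}
Let $\alpha, \beta$ be simple restricted roots. Let $N_{\beta} \subseteq N$ and $N_{-\alpha} \subseteq N^-$ be the groups with Lie algebras
$\mathfrak{g}_{\beta} + \mathfrak{g}_{2\beta}$ and $\mathfrak{g}_{-\alpha} + \mathfrak{g}_{-2\alpha}$. Take $u \in N_{\beta}$ and
$v \in N_{-\alpha}$ with $u^{-1}v \in N^-MAN$; this holds for almost all $(u,v)$. Then
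$$b_{u,v}(g) := b(gP, gvP; \, gP^-, guP^-)$$
is a measurable function on $\Gamma \backslash G$, defined almost everywhere. For $a \in A$,
\begin{equation}\label{conj}
b_{u,v}(ga) = b_{aua^{-1}, \, ava^{-1}}(g).
\end{equation}
We show that $b_{u,v}$ is constant.

Suppose $\alpha = \beta$. Since $r \ge 2$, there is an $a \ne 1$ in $\exp(\ker\alpha)$. It commutes with $u$ and $v$, so $b_{u,v}$ is
constant by (\ref{conj}) and (ii).

Suppose $\alpha \ne \beta$. Then $u$ and $v$ commute. With $\Phi(g) := \phi(gP,gP^-)$ we therefore have
$$b_{u,v}(g) = \Phi(g) - \Phi(gu) - \Phi(gv) + \Phi(guv).$$
Right translation is continuous for local convergence in measure on $G$. Hence $b_{u,v} \to 0$ in measure on $\Gamma \backslash G$ as $u \to 1$.
Choose $a \in \exp(\ker\alpha)$ with $\beta(\log a) < 0$. By (\ref{conj}), $b_{u,v}$ has the same distribution as $b_{a^mua^{-m},v}$ for
every $m$, and $a^mua^{-m} \to 1$. So $b_{u,v} = 0$.

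Now fix $h$ and put $\psi(x,y) := \phi(x,y) - \phi(hx,hy)$. Let $P_{\alpha} := \langle P, N_{-\alpha} \rangle$ and
$P^-_{\beta} := \langle P^-, N_{\beta} \rangle$. Consider the quadruples for which $x, x'$ lie in one fibre of $G/P \to G/P_{\alpha}$ and
$y, y'$ lie in one fibre of $G/P^- \to G/P^-_{\beta}$. The map $(g,u,v) \mapsto (gP,gvP;gP^-,guP^-)$ is a submersion onto a conull open
subset of this manifold. As $b_{u,v}(hg) = b_{u,v}(g)$, the cross-ratio of $\psi$ vanishes on almost all such quadruples.

The groups $P_{\alpha}$ generate $G$. So a measurable function on $G/P$ which is essentially constant on the fibres of every
$G/P \to G/P_{\alpha}$ is essentially constant, and likewise on $G/P^-$. Apply this first to $x \mapsto \psi(x,y) - \psi(x,y')$, for almost all
$y, y'$ in one fibre. Then apply it to $y \mapsto \psi(x,y) - \psi(x',y)$, for almost all $(x,x')$. We find that the cross-ratio of $\psi$
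vanishes almost everywhere, which is the claim.
\end{proof}

\begin{claim}\label{formula}
There are $\chi_0 \in \fa^*$ and measurable functions $f, f'$ on $G$ such that, for every $\gamma \in \Gamma$ and almost all $(g,g') \in G \times G$,
$$\log\big(c^+(\gamma,gP) \, k(\gamma gP, g'P^-)\big) = \chi_0\big(H(g'^{-1}\gamma g)\big) + f'(g') - f(g).$$
\end{claim}

\begin{proof}
The function $\sigma(h,\cdot)$ in Claim \ref{split} is unique up to an additive constant. Normalizing it by
$\int \arctan\sigma(h,x) \, d\nu(x) = 0$, we may choose $\sigma$ Borel on $G \times G/P$. By uniqueness,
$$\sigma(hh',x) - \sigma(h,h'x) - \sigma(h',x)$$
does not depend on $x$. It is a real Borel $2$-cocycle on $G$. It becomes a coboundary on $\widetilde{G}$, because central extensions by $\R$ of a
simply connected semi-simple Lie group split (cf.\ \cite{Mo}). So, after changing the constants, $\sigma$ is a cocycle for the action of
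$\widetilde{G}$ on $G/P$.

Let $\widetilde{\Gamma} < \widetilde{G}$ be the preimage of $\Gamma$. By Theorem \ref{ThBd}(1) and uniqueness, $\sigma - \log c^+$ does not depend on
$x$ when restricted to $\widetilde{\Gamma}$. It is thus a homomorphism $\widetilde{\Gamma} \to \R$, and is zero by (iii). In particular $\sigma$ vanishes
on the kernel of $\widetilde{G} \to G$. So it descends to a cocycle of $G$ which extends $\log c^+$. We adjust $\sigma'$ accordingly.

Cocycles over a transitive action come from homomorphisms of the stabilizer (cf.\ \cite[\S 4.2 and Appendix B]{Zi}). A continuous homomorphism
$P \to \R$ kills $MN$. Hence there are $\chi_0 \in \fa^*$ and a measurable $f : G \to \R$ with
$$f(gman) = f(g) + \chi_0(\log a), \qquad \sigma(h,gP) = f(hg) - f(g),$$
the second equality holding, for each $h$, for almost all $g$.

Set $f'(g) := \phi(gP,gP^-) + f(g)$. Then $f'(hg) - f'(g) = -\sigma'(h,gP^-)$. So for each $v \in P^-$, the function $f'(gv) - f'(g)$ is invariant
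under left translations, hence essentially constant. This constant is a homomorphism $P^- \to \R$, so it vanishes on $N^-$.
If $g'^{-1}g = vman$ with $v \in N^-$, we conclude that almost everywhere
$$\phi(gP,g'P^-) + f(g) = f'(g'v) + \chi_0(\log a) = f'(g') + \chi_0\big(H(g'^{-1}g)\big).$$
Replace $g$ by $\gamma g$ and use $\log c^+(\gamma,gP) = f(\gamma g) - f(g)$.
\end{proof}

Choose $g$ and $g'$ independently, according to a left $K$-invariant probability measure on $G$ with a continuous, compactly supported density.
Then $gP$ and $g'P^-$ have law $\nu$. We check that $H(g'^{-1}\gamma g) - \kappa(\gamma)$ is bounded in probability, uniformly in $\gamma$.

There are irreducible real representations $\pi_1, \dots, \pi_r$ of $G$ whose highest weights $\varpi_i$ form a basis of $\fa^*$, and whose highest
weight spaces are lines $\R v_i$. For suitable scalar products, with $\|v_i\| = 1$,
$$\|\pi_i(h)\| = e^{\varpi_i(\kappa(h))}, \qquad |(\pi_i(h)v_i, v_i)| = e^{\varpi_i(H(h))}$$
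(cf.\ \cite[Chapter 6]{BQ}). For an endomorphism $T$ of norm one, the analytic function $(\pi_i(g')^{-1}T\pi_i(g)v_i, v_i)$ of $(g,g')$ is nonzero by
irreducibility, so it vanishes only on a null set. By compactness of the unit sphere, the logarithm of its absolute value is bounded in probability,
uniformly in $T$. Taking $T = \pi_i(\gamma)/\|\pi_i(\gamma)\|$ gives the assertion.

Compare this with Claim \ref{formula} and Theorem \ref{ThBd}(2). For each $\gamma$, the exceptional sets have total measure less than $1$ once the
bounds are large enough. Hence, with $\chi := \chi_0/p$,
\begin{equation}\label{main}
\log\deg_1(\gamma) = \chi(\kappa(\gamma)) + O(1) \qquad (\gamma \in \Gamma).
\end{equation}
Here $\chi \ne 0$, since $\deg_1$ is unbounded. The next lemma completes the proof of Theorem \ref{ThKey}.

\begin{lemma}\label{count}
The form $\chi$ is dominant, and $|W\chi| \le e$.
\end{lemma}

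\begin{proof}
For $Z \in \fa$, let $Z^+$ be its conjugate in $\fa^+$, and put $\ell(Z) := \chi(Z^+)$. By (iv), there are $g_0 \in G$ and elements
$\gamma_Z \in \Gamma \cap g_0MAg_0^{-1}$ such that $g_0^{-1}\gamma_Zg_0$ has $A$-component $\exp(Z + O(1))$. We take $\gamma_0 = 1$.
Set $\omega_Z := \gamma_Z\omega$. By (\ref{main}),
$$\log\big(\omega_Z \, \omega_{Z'}^{e-1}\big) = \ell(Z - Z') + O(1).$$
By (\ref{sub}), the positively homogeneous function $\ell$ is subadditive, hence convex. It agrees with a conjugate of $\chi$ on each chamber.
So $\ell = \max_{w \in W} w\chi$, and $\chi$ is dominant.

Let $\psi_1, \dots, \psi_m$ be the distinct conjugates of $\chi$, and let $Z_i \in \fa$ be dual to $\psi_i$ under the Killing form. There is a
$\theta > 0$ with $\psi_i(Z_j) \le \psi_j(Z_j) - \theta$ for $i \ne j$, and $\ell = \psi_i$ near $Z_i$. For $t > 0$, and $T$ large compared with $t$, set
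$$L_j := e^{-t\ell(Z_j)} \, \omega_{tZ_j}, \qquad B_i := e^{-T\ell(Z_i)} \, \omega_{-TZ_i}^{e-1} .$$
Then $\log(L_jB_i) = t(\psi_i(Z_j) - \psi_j(Z_j)) + O(1)$. Put $\varepsilon := e^{-\theta t}$. The numbers $L_i\omega^{e-1}$, $\omega B_i$ and $L_iB_i$
lie between two positive constants independent of $t$, while $L_jB_i = O(\varepsilon)$ for $j \ne i$.

Let $\eta_i := \varepsilon\omega + L_1 + \cdots + L_i$. Then $\eta_{i-1}B_i = O(\varepsilon)$, and (\ref{siu}) gives
$$\eta_i^e \, \ge \, L_i\eta_{i-1}^{e-1} \, \ge \, \frac{L_iB_i}{C \, \eta_{i-1}B_i} \, \eta_{i-1}^e \, \ge \, \frac{c}{\varepsilon} \, \eta_{i-1}^e ,$$
with $c > 0$ independent of $t$. Hence $\eta_m^e \ge c^m\varepsilon^{e-m}$. But $\eta_m^e$ stays bounded as $t \to \infty$, by (\ref{siu}).
So $m \le e$.
\end{proof}

\begin{setup}
{\bf Proof of Theorem \ref{ThA}}
\end{setup}

We may pass to a subgroup of finite index. Indeed, $\log d_1$ and $J$ are homogeneous under positive powers, while $\log\deg$ and $\kappa$ change by a
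bounded amount under multiplication by a fixed element.

By (iii), Theorem \ref{ThDec} applies to the $\Gamma$-cone $\CC_X$. Number the resulting cones so that $\deg_1$ is unbounded exactly on
$\CC_1, \dots, \CC_s$. On the others $d_1 = 1$. For $i \le s$, Theorem \ref{ThKey} gives a nonzero dominant form $\chi_i$ with
$|W\chi_i| \le \dim\CC_i$ and $\log\deg_1(\gamma \,|\, \CC_i) = \chi_i(\kappa(\gamma)) + O(1)$. Thus
$\log d_1(\gamma \,|\, \CC_i) = \chi_i(J(\gamma))$.

Theorem \ref{ThDec} now yields (1), (2) and (3) for $\deg_1(\gamma \,|\, \CC_X)$, which is a constant multiple of $\deg(\gamma^{-1})$.
Finally, $\kappa(\gamma^{-1}) = -w_0\kappa(\gamma)$, where $w_0$ is the longest element of $W$. Replacing each $\chi_i$ by $-w_0\chi_i$ preserves
dominance and the size of the orbit, and gives the theorem. \qed

\begin{setup}
{\bf Proof of Theorem \ref{ThB} and Corollary \ref{CorA}}
\end{setup}

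If some element has positive entropy, then $s \ge 1$ in Theorem \ref{ThA}. So $n \ge |W\chi_1| \ge w(G)$. By the table in the introduction,
$w(G) \ge r+1$, with equality only in type $A_r$. In that type, the dominant forms with exactly $r+1$ conjugates are the positive multiples of the
first and the last fundamental weight. If $n = r+1$, then $s = 1$ as well, and Theorem \ref{ThB} follows.

The root system is irreducible, so the nonzero dominant form $\chi_1$ is positive on $\fa^+ \setminus \{0\}$. By \cite{LMR}, $\|\kappa(\gamma)\|$ is
comparable to $|\gamma|$, up to an additive constant. Hence Theorem \ref{ThA}(3) gives the lower bound in Corollary \ref{CorA}, and (\ref{sub}) gives
the upper bound. If $\Gamma$ is cocompact, its elements are semi-simple. So $J(\gamma) = 0$ only if $\gamma$ lies in a compact subgroup of $G$, and then
$\gamma$ has finite order. The last assertion now follows from Theorem \ref{ThA}(2). \qed

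\providecommand{\BPP}{\mathbb{P}}

\end{document}
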